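# Refined topological recursion in every degree and genus, and Jack-deformed Hurwitz numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the refined ($\beta$-deformed) topological recursion for simply ramified spectral curves of arbitrary degree and genus, and prove that it produces symmetric differentials. It was previously defined only in degree two, and known to be consistent to all orders only in genus zero. We then prove that it computes the Jack deformation of the Orlov–Scherbin $n$-point functions. This holds for generic rational weights of any degree and for simple Hurwitz numbers.

## 1. Introduction

Let $G(u)=1+\cdots$ and $y(z)=\sum_{k\ge1}s_kz^k\ne0$ be power series. Fix $\alpha>0$ and put $\mathfrak b=\sqrt\alpha-1/\sqrt\alpha$. Write the Jack functions $J_\lambda$ with parameter $\alpha$ in the variables $p_k=\frac{\hbar}{\sqrt\alpha}\sum_ix_i^k$, and define

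$$\mathcal DJ_\lambda=\prod_{(i,j)\in\lambda}G\Big(\hbar\sqrt\alpha\,(j-1)-\tfrac{\hbar}{\sqrt\alpha}(i-1)\Big)J_\lambda,\qquad \tau=\mathcal D\exp\sum_k\frac{s_kp_k}{k\hbar^2}.$$

The $n$-point functions are given by

$$\sum_{g\in\frac12\mathbb Z_{\ge0}}\hbar^{2g}H_{g,n}=\prod_{i=1}^n\Big(\sum_kX_i^k\partial_{p_k}\Big)\,\hbar^2\log\tau\,\Big|_{p=0}.$$

Their coefficients are the weighted double $b$-Hurwitz numbers of Chapuy and Dołęga [CD], which count branched coverings by possibly non-orientable surfaces.

**Previous results.** For $\alpha=1$, $\tau$ is the Orlov–Scherbin partition function. Bychkov, Dunin-Barkowski, Kazarian and Shadrin [BDKS1] found closed formulas for $H_{g,n}$ on the curve $X=z/G(y(z))$. From these they derived [BDKS2] the topological recursion of [EO], extending the results for simple Hurwitz numbers [EMS] and polynomial weights [ACEH]. Their fermionic method is not available for general $\alpha$.

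A $\beta$-deformed recursion was proposed by Chekhov and Eynard in 2006 [CE]. Kidwai and Osuga [KO, Os] made it rigorous for coverings of degree two, and this is still its scope in [FO]. Osuga proved that the refined loop equations have a symmetric solution when the curve is rational or $2g-2+n=1$. He conjectured this for all hyperelliptic curves. The non-commutative recursion of [BEMP] is a different expansion, around a differential operator instead of a curve.

Chidambaram, Dołęga and Osuga [CDO2] proved refined recursion for $y(z)=z$ and four weights whose curves have degree two. They remark that their method should give rationality for all rational $G$ when $y(z)=z$. They also note that no refined recursion is defined in higher degree, and call applications to such curves "wide-open".

**New results.** Theorem A constructs the recursion in every degree and genus. Theorem B shows that it computes the $H_{g,n}$.

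The recursion needs one new ingredient, an auxiliary differential that lives on pairs of points in a fibre. The proofs rest on a Jack analogue of the principal identity of [BDKS1]: the operator $\mathcal D$ acts locally on the curve. We show that every solution of the refined loop equations comes locally from holomorphic data through such an operator. For $\alpha=1$, the idea of deducing loop equations from holomorphic dual data is due to [BDKS2, ABDKS].

We do not treat higher-order or Bessel-type ramification, Hurwitz numbers with internal faces, or free energies.

## 2. The recursion and the main theorems

Let $\pi:\Sigma\to\Sigma_0$ be a branched covering of compact connected Riemann surfaces, and let $\mathfrak b\in\mathbb C$. Fix $A$-cycles on $\Sigma$ and let $\omega_{0,2}=B$ be the normalized bidifferential. Let $\omega_{0,1}$ and $\omega_{1/2,1}$ be meromorphic 1-forms. In a local coordinate $x$ on $\Sigma_0$ we write $\omega_{0,1}=y\,dx$.

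The *antidiagonal* is the closure in $\Sigma^2$ of the set of pairs of distinct points in one fibre. We write $z\sim z'$ for its points. It carries the 1-form

$$\Delta=\omega_{0,1}(z)-\omega_{0,1}(z').$$

These data form a *refined spectral curve* if the following conditions hold for some finite set $\mathcal P\subset\Sigma_0$.

**(S1)** Over $\Sigma_0\setminus\mathcal P$, the function $y$ is holomorphic and the ramification is simple. The map $(x,y)$ is an embedding there, except for nodes at which two unramified branches cross transversally. Let $\mathcal R$ consist of the ramification points and the preimages of nodes in this region. There $\omega_{1/2,1}$ has at most simple poles, all in $\mathcal R$. Its residue at a ramification point is $-\mathfrak b/2$, and its two residues at a node add up to $-\mathfrak b$.

**(S2)** Over $\mathcal P$, the form $\omega_{1/2,1}$ has at most simple poles. On each local branch of the antidiagonal over $\mathcal P$, one of the following holds:

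- $\Delta$ has a pole;
- both points are unramified, $\Delta$ is holomorphic and nonzero, and $\omega_{1/2,1}(z)-\omega_{1/2,1}(z')$ is holomorphic.

Write $I=(z_1,\dots,z_n)$ and call these variables *spectators*. The *weight* of $\omega_{g,n+1}$ is $2g+n$. In weights 0 and 1, put $\bar\omega_{g,n+1}(z,z';I)=\omega_{g,n+1}(z',I)$ for $z\sim z'$. In weight at least 2, define successively

$$R_{g,n+1}(z,z';I)=\bar\omega_{g-1,n+2}(z,z';z,I)+{\sum}'\,\omega_{g_1,|I_1|+1}(z,I_1)\,\bar\omega_{g_2,|I_2|+1}(z,z';I_2)-\mathfrak b\,\Delta\,d\,\frac{\omega_{g-\frac12,n+1}(z,I)}{\Delta},\tag{1}$$

$$\eta_{g,n+1}(z,z';I)=\frac{R_{g,n+1}(z,z';I)-R_{g,n+1}(z',z;I)}{\Delta},\tag{2}$$

$$\omega_{g,n+1}(z_0,I)=\sum_{a\in\mathcal R}\operatorname*{Res}_{z=a}\Big(\int_a^zB(z_0,\cdot)\Big)\frac{R_{g,n+1}}{\Delta}+\sum_{j=1}^n\sum_{a\sim z_j}\operatorname*{Res}_{(z,z')=(a,z_j)}\Big(\int_a^zB(z_0,\cdot)\Big)\eta_{g,n+1},\tag{3}$$

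$$\bar\omega_{g,n+1}(z,z';I)=\omega_{g,n+1}(z',I)-\eta_{g,n+1}(z,z';I).\tag{4}$$

The sum in (1) runs over $g_1+g_2=g$ and $I_1\sqcup I_2=I$, omitting factors of weight zero. Terms of negative genus vanish. In the first sum of (3), $z'$ is the conjugate point near the ramification point, or the point on the other branch of the node. Note that $\eta$ is symmetric in $z,z'$.

**Theorem A.** *On every refined spectral curve the recursion is well defined: $\bar\omega(z,z';w,I)$ has no pole along $w=z$. For $2g-2+n>0$, the form $\omega_{g,n}$ is symmetric and has poles only along $z_i\in\mathcal R$ and $z_i\sim z_j$. Its residues and $A$-periods vanish.*

For Hurwitz numbers, put $\gamma(z)=G(y(z))$, $X=z/\gamma(z)$ and $X_i=X(z_i)$. Let $\omega^H_{g,n}=d_1\cdots d_nH_{g,n}$, with $dX_1dX_2/(X_1-X_2)^2$ added when $(g,n)=(0,2)$.

**Theorem B.**

1. *If $G$ and $y$ are rational, every $\omega^H_{g,n}$ is rational in $z_1,\dots,z_n$. For all $G$ and $y$,*
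$$\omega^H_{0,1}=y\frac{dX}{X},\qquad\omega^H_{0,2}=\frac{dz_1dz_2}{(z_1-z_2)^2},\qquad\omega^H_{1/2,1}=-\frac{\mathfrak b}{2}\,d\log(\gamma-z\gamma').\tag{5}$$
2. *Let $G$ be rational and $y$ a polynomial. Assume that the zeros and poles of $\gamma$ and the critical points of $X$ in $\mathbb C$ are simple. If $X(\infty)\in\mathbb C^*$, assume it is not a critical value. Then $X:\mathbb P^1\to\mathbb P^1$ and (5) form a refined spectral curve, and $\omega^H_{g,n}=\omega_{g,n}$ for all $g,n$.*
3. *For $G(u)=e^u$ and $y(z)=z$, the $\omega^H_{g,n}$ are meromorphic on $\mathbb C^n$ and satisfy (1)–(4) on the curve $X=ze^{-z}$. The infinite sum in (3) is the limit of the sums over $|a|<r_k$, for suitable radii $r_k\to\infty$.*

The assumptions of part 2 hold for generic $G$ and $y$ of any prescribed degrees. Each Hurwitz number is a polynomial in finitely many coefficients of $G$ and $y$, so these cases determine all of them. Part 3 is the Jack deformation of the Bouchard–Mariño conjecture.

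## 3. Loop equations

Let $U$ be a possibly disconnected Riemann surface on which $(x,y)$ is an embedding with simple ramification. A family of symmetric meromorphic differentials with $\omega_{0,1}=y\,dx$ is a *solution* if it has these properties:

- $\omega_{0,2}$ has only the standard double pole on the diagonal, and $\omega_{1/2,1}$ is as in (S1).
- In weight at least 2, poles occur only at ramification points and on antidiagonals.
- In weight at least 2 and for generic $I$, the form $\omega(z,I)-R/\Delta$ is holomorphic at ramification points, and $\omega(z,I)-\eta$ is holomorphic at $z'=z_j$.

Here $R,\eta,\bar\omega$ are given by (1), (2) and (4). The last condition says that $\bar\omega(z,z';I)$ is regular at $z=z_j$, so (1) makes sense in the next weight. We also speak of solutions up to a given weight. Every principal part is prescribed by lower weights, which gives the following.

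**Lemma 1.** *Two solutions that agree in weights below $m\ge1$ differ in weight $m$ by holomorphic forms.*

We use generating series $f(z;I)$, which consist of one power series in $\hbar$ for each number of spectators. They are multiplied by the rule

$$(ff')(z;I)=\sum_{I_1\sqcup I_2=I}f(z;I_1)f'(z;I_2).$$

A term $\hbar^{2g}$ with $n$ spectators has weight $2g+n$, and $f^{(m)}$ denotes the part of weight $m$. Put

$$J(z;I)=\sum_g\hbar^{2g}\,\frac{\omega_{g,|I|+1}(z,I)}{dx\,dx_1\cdots dx_n}.$$

A *double piece* is a small open set $U'\subset U$ that covers a disc $V$ with degree two. It surrounds either a ramification point or two unramified points $a\sim a'$.

**Lemma 2.** *Let the $\omega_{g,n}$ be symmetric, with poles only at ramification points and on antidiagonals, apart from the standard pole of $\omega_{0,2}$. Suppose that for each sufficiently small double piece $U'$ and each generic finite set $I_0$ there is a series $\bar J(z;I)$, defined for $z\in U'$ and spectators in $U'$ or near $I_0$. Suppose that $\bar J$ is regular along $z=z_j$, and that*

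$$\sigma_1=J+\bar J,\qquad\sigma_2=J\bar J+\hbar^2\bar J(z;z,I)-\hbar\mathfrak b\,\partial_xJ\tag{6}$$

*depend on $z$ only through $x$, and are holomorphic on $V$ when the spectators are near $I_0$. Then the family is a solution. Conversely, every solution admits such a $\bar J$.*

Formula (6) is the quantum Miura transformation of rank two. For $\mathfrak b=0$ it gives the abstract loop equations of [BEO].

*Proof.* Write $\tilde y=y(z')$. Both $y$ and $\tilde y$ are roots of $Y^2-\sigma_1^{(0)}Y+\sigma_2^{(0)}$, so $\bar J^{(0)}=\tilde y$. For $m\ge1$,

$$\sigma_2^{(m)}=y\,\sigma_1^{(m)}-(y-\tilde y)J^{(m)}+\rho^{(m)},\tag{7}$$

where $\rho^{(m)}$ collects the terms built from lower weights. Subtracting the same equation at $z'$ gives

$$\bar J^{(m)}(z)=J^{(m)}(z')-\frac{\rho^{(m)}(z)-\rho^{(m)}(z')}{y-\tilde y}.\tag{8}$$

Since $\rho^{(1)}=-\hbar\mathfrak b\,\partial_xy$, we get $\bar J^{(1)}=J^{(1)}(z')+\hbar\mathfrak b\,\partial_x\log(y-\tilde y)$. In higher weights this logarithmic term combines with $-\hbar\mathfrak b\,\partial_xJ$ to give the last term of (1). By induction, for $m\ge2$, the series $\rho^{(m)}$ represents $R$ and (8) is (4).

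Regularity of $\bar J$ at $z=z_j$ is now the required condition on the antidiagonal. At a ramification point $dx/(y-\tilde y)$ is holomorphic and nonzero. So (7) shows that $J^{(m)}dx-\rho^{(m)}dx/(y-\tilde y)$ is holomorphic there. This is the required condition, including the residue $-\mathfrak b/2$ when $m=1$.

Conversely, define $\bar J$ by (8). Then $\sigma_1,\sigma_2$ are invariant under $z\leftrightarrow z'$. By (7), $y\sigma_1-\sigma_2$ is holomorphic at a ramification point. Its odd and even parts show that $\sigma_1$ and $\sigma_2$ are holomorphic. ∎

## 4. The Lax equation

Identify a series $f(X;p_1,p_2,\dots)$ with the generating series $\prod_{j\in I}(\sum_kX_j^k\partial_{p_k})f|_{p=0}$. Write $D=X\partial_X$, with a subscript when it acts on a spectator. Define

$$(\delta f)(z;I)=D_wf(z;w,I)\big|_{w=z},\qquad(\operatorname{tr}f)(I)=\sum_jf(z_j;I\setminus z_j),$$

$$(\nabla f)(z;I)=\sum_j\frac{X_j}{X-X_j}\big(f(z;I\setminus z_j)-f(z_j;I\setminus z_j)\big).$$

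Here $z,z_j$ denote the points with coordinates $X,X_j$. In the variables $p$, we have $\delta=\sum_kkX^k\partial_{p_k}$. The operators $\operatorname{tr}$ and $\nabla$ are linear over $\mathbb C[p]$, with $\operatorname{tr}X^k=p_k$ for $k\ge1$ and $\nabla X^a=\sum_{k=1}^ap_kX^{a-k}$. Put

$$\Lambda=\hbar^2\delta+\hbar\mathfrak bD+\nabla.$$

This is the Lax operator of Nazarov and Sklyanin [NS], also used in [CD, CDO1].

**Lemma 3.** *The operator $\mathcal D$ extends to series in $X$ and $p$ so that $\mathcal D\Lambda=\Lambda\mathcal D$ and $\mathcal DX=XG(\Lambda)\mathcal D$. It commutes with $\operatorname{tr}$ on multiples of $X$.*

*Proof.* We use the following facts about the nonsymmetric Jack polynomials $E_\kappa$, $\kappa\in\mathbb Z_{\ge0}^N$ [KS].

- They form an eigenbasis of $\xi_1=\alpha x_1\partial_{x_1}+\sum_{j>1}\frac{x_j}{x_1-x_j}(1-s_{1j})$, where $s_{1j}$ exchanges $x_1$ and $x_j$. The eigenvalue is $\alpha\kappa_1-\#\{j:\kappa_j>\kappa_1\}$.
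- The span $V_\lambda$ of the $E_\kappa$ with $\kappa$ a permutation of $\lambda$ is $S_N$-stable and contains $J_\lambda$.
- $x_NE_\kappa(x_N,x_1,\dots,x_{N-1})=E_{(\kappa_2,\dots,\kappa_N,\kappa_1+1)}$.

Let $\mathcal D$ act on $V_\lambda$ by its eigenvalue on $J_\lambda$. It commutes with $S_N$ and with $\xi_1$. The polynomial $x_1E_\kappa$ lies in $V_{\lambda\cup\square}$, where the new box has column $\kappa_1+1$ and row $1+\#\{j:\kappa_j>\kappa_1\}$. Hence $\mathcal Dx_1=x_1G(\hbar\xi_1/\sqrt\alpha)\mathcal D$.

In degrees below $N$, the polynomials symmetric in $x_2,\dots,x_N$ are freely generated by $X=x_1$ and the $p_k$. On them, the two terms of $\hbar\xi_1/\sqrt\alpha$ equal $\hbar\sqrt\alpha D+\hbar^2\delta$ and $\nabla-\hbar D/\sqrt\alpha$. Their sum is $\Lambda$. On multiples of $X$, $\operatorname{tr}$ is a constant times symmetrization. Finally, $\mathcal D(X^af(p))=(XG(\Lambda))^a\mathcal Df$ shows that the extension does not depend on $N$. ∎

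More generally, let $F^\vee(p)$ be any series over $\mathbb C[[\hbar]]$ with $F^\vee(0)=0$. Define $F$ and $\Theta$ by

$$e^{F/\hbar^2}=\mathcal De^{F^\vee/\hbar^2},\qquad\Theta=e^{-F/\hbar^2}\,\mathcal D\,e^{F^\vee/\hbar^2}.$$

On the source of $\Theta$ we call the variable $z$ instead of $X$, and mark operators with $\vee$. Put

$$W=\delta F,\quad L=W+\Lambda,\quad Z=XG(L),\qquad W^\vee=\delta^\vee F^\vee,\quad L^\vee=W^\vee+\Lambda^\vee.$$

Since $L=e^{-F/\hbar^2}\Lambda e^{F/\hbar^2}$, Lemma 3 gives

$$L\Theta=\Theta L^\vee,\qquad X\Theta=\Theta\,zG(L^\vee)^{-1},\tag{9}$$

$$\Theta(z^ap_{k_1}\cdots p_{k_n})=Z^a\operatorname{tr}Z^{k_1}\cdots\operatorname{tr}Z^{k_n}\,1.\tag{10}$$

Each operator acts on everything to its right. Applying the first identity of (9) to $1$ gives

$$W=\Theta W^\vee.\tag{11}$$

Since $W^\vee$ is divisible by $z$, equations (10) and (11) determine $W$ by induction on the degree in $X,p$, where $\deg p_k=k$. In particular, $W$ contains no negative powers of $\hbar$.

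If $F^\vee$ depends on a parameter, then $\dot F=\Theta\dot F^\vee$. Therefore

$$\dot W=\delta\,\Theta\dot F^\vee\quad\text{at fixed }X,X_1,X_2,\dots\tag{12}$$

For Hurwitz numbers $W^\vee=y(z)$, and (11) becomes

$$W=y\big(XG(W+\Lambda)\big)\,1.\tag{13}$$

For $y(z)=z$ and rational $G$, constraints of this kind were obtained in [CDO1].

## 5. Localization

### 5.1. The transformation on an open set

Let $U\subset\mathbb C^*$ be open, with coordinate $z$. Let $F^\vee(I)$ be a generating series of symmetric holomorphic functions on powers of $U$. Let $y(z)$ be the weight-zero part of $W^\vee=\delta^\vee F^\vee$, and let $G$ be holomorphic and nowhere zero near $y(U)$. Put

$$X=z/G(y),\qquad Q=z\,\partial_z\log X.$$

We assume that neither $y$ nor $Q$ vanishes identically on a component.

A *field* is a generating series $f(z;I)$ of meromorphic functions, symmetric in $I$, with poles only at ramification points of $X$ and on its antidiagonals. A *state* is a field independent of $z$. Products, $D$, $\delta$, $\nabla$ and $\operatorname{tr}$ preserve fields. Both $\Lambda$ and $\operatorname{tr}$ raise weight by one.

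Let $a(z)$ be holomorphic and let $N$ be a weight-raising operator built from these operations. For holomorphic $\phi$, define

$$\phi(a+N)=\sum_{k\ge0}\operatorname*{Res}_u\,\phi(u)\,(u-a)^{-1}\big(N(u-a)^{-1}\big)^k\,du.\tag{14}$$

The residues are taken at the values of $a$ at $z$ and at all spectators. The sum is finite in each weight. Writing the residues as contour integrals shows that (14) preserves fields. It is the usual holomorphic functional calculus, so it is multiplicative in $\phi$.

For a field $W=y+\cdots$, this defines $L$ and $Z=XG(L)=z+\cdots$. For a holomorphic field $f$, set

$$\Theta f=\sum_{n\ge0}\frac1{n!}\operatorname*{Res}_{\zeta_0,\dots,\zeta_n}f(\zeta_0;\zeta_1,\dots,\zeta_n)\,(\zeta_0-Z)^{-1}\operatorname{tr}(\zeta_1-Z)^{-1}\cdots\operatorname{tr}(\zeta_n-Z)^{-1}\,1.\tag{15}$$

This operator maps states to states, and its weight-preserving part is the identity.

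In weight $m\ge1$, the term $W^{(m)}$ enters $\Theta W^\vee$ only as $y'(z)XG'(y)W^{(m)}=(1-Q)W^{(m)}$. So (11) takes the form

$$Q\,W^{(m)}=W^{\vee(m)}+\text{terms built from lower weights}.\tag{16}$$

It has a unique solution $W$, compatible with restriction to smaller open sets.

**Proposition 4.** *For this $W$, the function $D_1W(z_0;z_1,I)$ is symmetric in $z_0,z_1$, and (9) and (12) hold.*

*Proof.* It suffices to check each identity at tuples drawn from a finite set $E$ such that $X$ is injective near $E$ and $y\ne0$ on $E$. Each operation above uses only finitely many derivatives of its input at such tuples. Thus any given term of an identity depends only on finite jets of $F^\vee,\dot F^\vee,f$ at these tuples, and of $G$ at $y(E)$.

By Hermite interpolation we may replace these data by polynomials. We may also require that $G(0)=1$ and that $F^\vee,\dot F^\vee,f$ are divisible by every spectator. All terms are then rational functions, regular at the origin and polynomial in $\mathfrak b$.

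On polynomials, (15) is the symmetrization of (10). By uniqueness in (16), for real $\mathfrak b$ the Taylor series at the origin are those of Section 4. The identities hold for these series, hence everywhere and for all $\mathfrak b$. ∎

### 5.2. Holomorphic data give solutions

Define $\omega_{g,n+1}=[\hbar^{2g}]\,d_1\cdots d_nW\cdot dX/X$, adding $dX\,dX_1/(X-X_1)^2$ to $\omega_{0,2}$.

**Proposition 5.** *If $X$ has simple ramification, these forms are a solution, with $x=\log X$.*

*Proof.* The map $(X,y)$ is an embedding because $z=XG(y)$. The forms are symmetric by Proposition 4.

Restrict to the union of a double piece $U'\to V$ and small discs around a generic set $I_0$. There every holomorphic field can be written as $y\,a(X;I)-c(X;I)$, where $a(\xi;I)$ and $c(\xi;I)$ are holomorphic. On $U'$ take $a=(f(z)-f(z'))/(y(z)-y(z'))$, and on the other discs take $a=0$.

Let $\hat X=zG(L^\vee)^{-1}=X+\cdots$. For a holomorphic family of holomorphic states $a(\xi)$, put

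$$a(\hat X)=\operatorname*{Res}_\xi\,(\xi-\hat X)^{-1}a(\xi)\,d\xi.$$

This is a holomorphic field with leading term $a(X;I)$. Dividing successively in each weight, we find $a$ and $c$ with

$$(L^\vee)^21=L^\vee a(\hat X)-c(\hat X).$$

By (9), $\Theta(\xi-\hat X)^{-1}=(\xi-X)^{-1}\Theta$. Applying $\Theta$ therefore gives

$$L\big(S(X)-W\big)=T(X),\qquad S(\xi)=\Theta a(\xi),\quad T(\xi)=\Theta c(\xi).\tag{17}$$

The states $S(\xi)$ and $T(\xi)$ depend holomorphically on $\xi$.

Apply $D_j$ in every spectator, and let $\bar J$ be the resulting derivative of $S(X)-W$. It is a field, so it is regular along $z=z_j$. After differentiation, $\nabla$ becomes multiplication by the one-spectator series

$$P=\frac{XX_1}{(X-X_1)^2},$$

plus terms that depend on $z$ only through $X$. Moreover, $J$ is $P$ plus the derivative of $W$.

Thus $J+\bar J$ depends on $z$ only through $X$. By (17), so does $J\bar J+\hbar^2\bar J(z;z,I)+\hbar\mathfrak bD\bar J$. Both are holomorphic on $V$ for spectators near $I_0$. Subtracting $\hbar\mathfrak bD(J+\bar J)$ from the second gives $\sigma_2$, and Lemma 2 applies. ∎

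### 5.3. Every solution arises locally in this way

**Proposition 6.** *Take a solution in weights below $m$ and a finite set $E$. On a neighbourhood of $E$, the solution extends to all weights. The extension can be chosen so that every form of weight at least 2 equals $d_0\cdots d_n$ of a meromorphic function.*

*Proof.* Choose a coordinate $X$ near the image of $E$ in the base, injective and with values in $\mathbb C^*$. Write $\omega_{0,1}=y\,dX/X$. Adding a constant to $y$ does not change $\Delta$. After adding a generic constant, $z=Xy$ is a nonvanishing injective coordinate on a union $U$ of small discs around $E$. This uses the fact that $(X,y)$ is an embedding.

Take $G(u)=u$ and start with $F^\vee(z)=\int y\,dz/z$. Proposition 5 gives a solution with the correct $\omega_{0,1}$. Suppose it agrees with the given solution below weight $k<m$. By Lemma 1, the difference in weight $k$ is $d_0\cdots d_n\phi$ with $\phi$ symmetric and holomorphic. By (16) and $dX/X=Q\,dz/z$, adding $\phi$ to $F^\vee$ corrects weight $k$ and leaves lower weights unchanged. This proves the extension statement.

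For exactness, let $\mathsf w$ be the weight operator, and replace $F^\vee$ by $\lambda^{2-\mathsf w}F^\vee$. At fixed $z$, this replaces $X$ by $X/\lambda$ and leaves $\Lambda$ unchanged. The new solution is $\lambda^{1-\mathsf w}W$. Indeed, this substitution turns $L$ into $\lambda\cdot\lambda^{-\mathsf w}L\lambda^{\mathsf w}$, and so conjugates $Z$ and $\Theta$ by $\lambda^{-\mathsf w}$.

At $\lambda=1$, equation (12) now reads

$$(1-\mathsf w)W+\sum_{i\ge0}D_iW=\delta\,\Theta\dot F^\vee.$$

By Proposition 4, $\sum_{i\ge0}D_iW=\delta\operatorname{tr}W$. Hence for $k\ne1$, the field $W^{(k)}$ is $\delta$ of a state. ∎

## 6. Proof of Theorem A

### 6.1. Curves without nodes

We first define a growth condition over $\mathcal P$. Let $a\sim a'$ lie over $\mathcal P$, with $\Delta$ having a pole on a branch through $(a,a')$. By (S2), $\Delta$ has a pole for every pair of distinct sheets through $a$ or $a'$.

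Write $x=t^M$, so that these sheets are holomorphic in $t$. Place some arguments of a differential on these sheets, with parameters $t_i$, and fix the others at generic points. Express the result in terms of the forms $dt_i/t_i$. The germs that occur have denominators that are products of factors $t_i$ and $t_i-\zeta t_j$ with $\zeta^M=1$. They therefore split into homogeneous components.

Call the differential *tame* if no component of negative degree ever occurs. Tameness is preserved by products, by $t_i\partial_{t_i}$ and by division by $\Delta$. It is also preserved by restriction to a diagonal that is not a pole, and by residues along $t_i=\zeta t_j$. Both $B$ and $\omega_{1/2,1}$ are tame.

We argue by induction on the weight $m\ge2$. Assume that in lower weights the theorem holds, the forms are a solution over $\Sigma_0\setminus\mathcal P$, and those of positive weight are tame. Formulas (1), (2) and (4) then give three facts about $R$ and $\eta$ up to weight $m$.

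- They are tame.
- Their $A$-periods in each spectator vanish.
- Their poles lie where $z$ or $z'$ is in $\mathcal R\cup\pi^{-1}(\mathcal P)$, where $z_j\in\mathcal R$, where $\pi(z)=\pi(z_j)$, or where $z_i\sim z_j$.

Let $\omega(z_0;I)$ be the right side of (3) in weight $m$. It is meromorphic and symmetric in $I$. By Proposition 6, the principal parts prescribed in Section 3 have no residues. So $\omega$ has exactly these principal parts in $z_0$, and zero $A$-periods in $z_0$. If $I$ is empty, only Step 5 is needed. Otherwise write $I=(z_1,I')$ and fix a generic $I'$.

**Step 1: $\omega$ has no pole along $z_1=a'$ for $a'$ over $\mathcal P$.** By the list of poles, only the terms of (3) with $j=1$ could have such a pole. Consider one branch of the antidiagonal, passing through $(a,a')$. Since $\eta$ has no residue at $z'=z_1$, we may use the kernel $\int_a^zB$ with this fixed $a$.

If $\Delta$ has a pole on the branch, then $\eta$ is tame and the kernel is $O(t)$. So the contribution is $o(|dx_1/x_1|)$.

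Otherwise, by (S2), subtracting local pullbacks from $\Sigma_0$ makes $\omega_{0,1}$ and $\omega_{1/2,1}$ holomorphic at $a$ and $a'$. This leaves $\Delta$ unchanged. It changes $R$ only by terms symmetric in $z,z'$, because $\omega+\bar\omega$ is symmetric. So $\eta$ is unchanged. All ingredients of $\eta$ are now regular along this fibre, and the contribution is holomorphic in $z_1$.

The total is meromorphic in $z_1$ and is $o(|dx_1/x_1|)$. Hence it is holomorphic at $a'$.

**Step 2: local structure of the asymmetry.** Put

$$\Omega(z_0,z_1)=\omega(z_0;z_1,I')-\omega(z_1;z_0,I').$$

Take any two points $a_0,a_1$ not over $\mathcal P$. Proposition 6 gives a symmetric extension $\omega^{\rm loc}$ near $\{a_0,a_1\}\cup I'$.

The difference $\omega(z_0;z_1,I')-\omega^{\rm loc}$ is holomorphic in $z_0$ for generic $z_1$. Its poles therefore lie on lines $z_1=\text{const}$. Likewise, the poles of $\omega(z_1;z_0,I')-\omega^{\rm loc}$ lie on lines $z_0=\text{const}$.

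It follows that $\Omega$ has no pole on the antidiagonal. Together with Step 1, it also follows that each coefficient of its principal part along a line $z_1=a_1$ is a holomorphic form in $z_0$ on all of $\Sigma$.

**Step 3: $\Omega$ is holomorphic.** These coefficients have zero $A$-periods. For the first term of $\Omega$, this holds by construction. For the second, the principal part is that of $R/\Delta$ or $\eta$, with $z_0$ as a spectator. So the coefficients vanish, and by antisymmetry $\Omega$ is holomorphic.

The two differences in Step 2 now have the same poles, so neither has any. By Proposition 6, away from $\mathcal P$ the form $\omega$ is locally $d_0d_1\Phi$ with $\Phi$ meromorphic.

**Step 4: $\Omega=0$.** The two iterated integrals of $\omega$ over $A_i\times A_j$ agree. To see this, cut the torus into small rectangles with generic corners. Paths can be moved off the poles, because there are no residues. On each rectangle, either iterated integral is the alternating sum of $\Phi$ at the four corners.

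One of the two iterated integrals vanishes by construction. So all double $A$-periods of the holomorphic bidifferential $\Omega$ vanish, and $\Omega=0$. Symmetry now gives the statements about poles, residues and periods in every variable.

**Step 5: $\omega$ is tame.** Consider a homogeneous component of negative degree. It has no pole along $t_i=0$ or on a diagonal, because $\omega$ has none. It has no pole on an antidiagonal, because $\omega-\eta$ is regular there and $\eta$ is tame. It is therefore a polynomial of negative degree, and so it is zero. This completes the induction.

### 6.2. Nodes

We smooth the nodes and pass to the limit. Let $\nu$ be a form whose only poles are simple ones at the two preimages of each node, with residues $\pm1$. Let $y_i$ and $\nu_i$ be the values of $y$ and $\nu/dx$ on the sheets. Consider the curves

$$\Sigma_\varepsilon:\qquad\prod_i(Y-y_i)+\varepsilon\sum_i\nu_i\prod_{j\ne i}(Y-y_j)=0.$$

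Away from $\mathcal P$ the coefficients are holomorphic, and the second sum is nonzero at each node. So for small $\varepsilon\ne0$, each node becomes an annulus containing two simple ramification points.

Over $\mathcal P$, condition (S2) makes $\nu_i/(y_i-y_j)$ bounded. The roots there are $Y=y_i-\varepsilon\nu_i(1+O(\varepsilon))$. Thus the local covering is unchanged, and $\omega_{0,1}$ changes by a small holomorphic form.

Add the vanishing cycles to the $A$-cycles. Define $\omega^\varepsilon_{1/2,1}$ to have residue $-\mathfrak b/2$ at the ramification points away from $\mathcal P$, and its old residues over $\mathcal P$. Require it to have its old integrals over the $A$-cycles and over one boundary circle of each annulus. We obtain a refined spectral curve without nodes.

Normalized holomorphic differentials, differentials of the third kind, and the bidifferential converge under this degeneration, locally uniformly away from nodes and poles [Fa, Ya]. This covers $B^\varepsilon$. It also covers $\omega^\varepsilon_{1/2,1}$, after adding $\frac{\mathfrak b}2d\log\prod_{z'\sim z}(\Delta/\vartheta)$ to remove its poles in the annuli. Here $\vartheta$ is a fixed meromorphic form on $\Sigma_0$ without zeros or poles on $\pi(\mathcal R)$.

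The two residues in (3) inside an annulus combine into an integral over its boundary. The kernel is a primitive of $B^\varepsilon$, which is single-valued on the annulus. Its additive constant is irrelevant, since $R/\Delta$ has no residues. Choose the primitive whose constant Laurent coefficient is zero. On each boundary circle it tends to $\int_a^zB$, where $a$ is the corresponding preimage of the node.

By induction, $\omega^\varepsilon$ and $\bar\omega^\varepsilon$ converge at generic points, and also across diagonals by Cauchy's formula. The limits satisfy (1)–(4) and are symmetric. Formula (3) gives the claims about poles, residues and periods in $z_0$, and symmetry gives the rest. ∎

## 7. Proof of Theorem B

### 7.1. Rationality and the initial forms

Weight zero of (13) gives $W^{(0)}=y(z)$. For $m\ge1$, it gives

$$Q\,W^{(m)}=\big(y(Z)\,1\big)^{(m)},\tag{18}$$

where from now on $L$ and $Z$ are formed from $W$ truncated to weights below $m$. For rational $G$ and $y$, every operation in (18) preserves rational functions. This proves rationality.

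The function $H_{0,2}$ does not depend on $\mathfrak b$. By [BDKS1, Theorem 1.1], it equals $\log\frac{z_1^{-1}-z_2^{-1}}{X_1^{-1}-X_2^{-1}}$.

To first order in $\hbar$ and without spectators,

$$Z=XG(W)+\hbar\mathfrak b\,X\big(G'(y)D+\tfrac12G''(y)\,Dy\big).$$

So (18) gives $Q\,DH_{1/2,1}=\frac{\mathfrak b}{2}XD\gamma'$. This proves (5) and part 1.

### 7.2. Rational weights

Let $\mathcal P=\{0,\infty,X(\infty)\}$. Condition (S1) follows from $z=XG(y)$ and (5). Write $e=\deg y$ and $G(u)\asymp u^d$ at infinity, so that $X\asymp z^{1-de}$.

For (S2), first take two finite points over $X=0$ or $X=\infty$. If their values of $y$ differ, then $\Delta$ has a pole. If both have $y=v$, write $G(u)=(u-v)^{\pm1}G_1(u)$. Then $y-v=(z/(XG_1(y)))^{\pm1}$, so $\Delta$ is holomorphic and nonzero. The residues of $\omega^H_{1/2,1}$ at the two points agree. For pairs involving $z=\infty$, the form $\Delta$ has a pole. When both sheets pass through $\infty$, this follows from $\gcd(e,de-1)=1$. Any remaining pairs lie over $X(\infty)\in\mathbb C^*$ and are unramified with distinct values of $y$.

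By Proposition 5, the $\omega^H_{g,n}$ are a solution where $z$ and $\gamma(z)$ lie in $\mathbb C^*$. They are regular at $z=0$. We claim that in weight $m\ge2$ they are also regular at the zeros and poles of $\gamma$, and have at most a simple pole at $\infty$.

Given the claim, induction shows that $\omega^H_{g,n}-\omega_{g,n}$ is a form on $\mathbb P^1$ with at most one pole, which is simple. It therefore vanishes.

To prove the claim, work on $U_0\sqcup U_1$. Here $U_0$ is near the point in question and $U_1$ is a small generic disc. In each case we use (18) and induction on $m$.

**A zero $a$ of $\gamma$.** Write $G=(u-v)G_1$ and use the coordinate $t=1/X$. Suppose that the truncation of $W-v$ is holomorphic and vanishes at $z=a$. We have $D=-t\partial_t$ and $X_j/(X-X_j)=t/(t_j-t)$. So $X(L-v)$ preserves holomorphic fields, and hence so does $Z$. Since $Q$ has a pole at $a$, the field $W^{(m)}$ is holomorphic and vanishes at $a$. Thus $W^{(m)}dX/X$ is regular.

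**A pole $a$ of $\gamma$.** Write $G=G_1/(u-v)$. Then $Z=K^{-1}G_1(L)$ with $K=(L-v)X^{-1}$. Explicitly,

$$Kf=\frac{W-v-\hbar\mathfrak b-\operatorname{tr}1}{X}f+\frac{\hbar^2\delta f+\hbar\mathfrak bDf}{X}+\sum_j\frac{f(z;I\setminus z_j)-f(z_j;I\setminus z_j)}{X-X_j}.$$

The formulas of Section 7.1 show that $W^{(1)}$ is holomorphic and equals $\hbar\mathfrak b+\operatorname{tr}1$ at $z=a$. Suppose the terms of weights $2,\dots,m-1$ are holomorphic and vanish at $a$. Then $K$ preserves holomorphic fields. Its leading term $(y-v)/X$ is a unit, so $K^{-1}$ and $Z$ preserve them too. We conclude as before.

**The point $\infty$ when $de=1$.** Now $X$ is a local coordinate, $y$ is linear, and $G$ is a linear polynomial plus simple fractions $c/(u-v)$. The linear part contributes nothing to (18). Suppose the truncation of $W-y$ is holomorphic. The geometric series for $(L-v)^{-1}1$ shows that this field is holomorphic and vanishes at $z=\infty$. Since $Q$ has a simple zero there, $W^{(m)}$ is holomorphic.

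**The point $\infty$ when $de\ne1$.** Let $U_0$ be $\lambda$ times a small disc around $1$, with $\lambda\to+\infty$. We show that $W^{(m)}=O(1)$ for $m\ge1$, locally uniformly in the rescaled coordinates. This gives at most a simple pole at $\infty$.

By induction and Cauchy's estimates, $N=L-y$ maps bounded fields to bounded fields. Split it into blocks $N_{ij}$, where the main variable of the output lies in $U_i$ and that of the input lies in $U_j$. A product of operators is then a sum over paths $i_0i_1\dots i_k$ in $\{0,1\}$.

Let $\chi_i$ be the size of $X$ on $U_i$, so that $\chi_0=\lambda^{1-de}$ and $\chi_1=1$. Only $\nabla$ has off-diagonal blocks, and its coefficient gives $N_{ij}=O(\min(1,\chi_j/\chi_i))$. Hence

$$X\,N_{i_0i_1}\cdots N_{i_{k-1}i_k}=O\big(\min_l\chi_{i_l}\big).\tag{19}$$

Now estimate the terms with $k\ge1$ in (14) for $Z=XG(L)$.

- The contour around $y(U_0)$ contributes only for paths that visit $U_0$. It gives $O(\chi_0\lambda^{e(d-1)})=O(\lambda^{1-e})$.
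- The contour around $y(U_1)$ contributes only for paths that visit $U_1$. It gives $O(\lambda^{-e})$ if the path also visits $U_0$, and $O(1)$ otherwise.

So the block $(1,1)$ of $Z-z$ is $O(1)$, and its other blocks are $O(\lambda^{1-e})$.

Expand $Z^k-z^k$, for $k\le e$, into words in $z$ and $Z-z$. A path that visits $U_0$ has one factor $O(\lambda^{1-e})$ and at most $e-1$ other factors, each $O(\lambda)$. The remaining paths are $O(1)$. Thus $y(Z)-y(z)=O(1)$. Since $Q\to1-de\ne0$ on $U_0$, equation (18) gives $W^{(m)}=O(1)$. This proves part 2.

### 7.3. The exponential weight

Here $Q=1-z$. By (18) and Proposition 5, the $\omega^H_{g,n}$ are meromorphic and form a solution. Their principal parts have no residues, by Proposition 6.

Fix a generic $I$. The number of solutions of $X(a)=X_j$ in an annulus of width one is bounded. So we can choose circles $|z|=r_k\to\infty$ that stay a fixed distance from all of them. By Cauchy's formula, (3) follows if $\omega^H(z,I)/dz$ is bounded on these circles and tends to zero in every non-imaginary direction.

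Let $U_1$ be a union of small discs around $I$. Let $U_0$ be a disc of small fixed radius around a point $\lambda$ on one of the circles. Estimate (19) still holds, with $\chi_0=|\lambda e^{-\lambda}|$. In (14), paths that stay in $U_0$ contribute $O(\lambda)$ to $Z$, and all other paths contribute $O(1)$. Since $|Q|\asymp|\lambda|$ on $U_0$, induction gives $W^{(m)}=O(1)$ for $m\ge1$.

For $z\in U_0$, only paths inside $U_0$ contribute to $W^{(m)}$, up to $O(1/\lambda)$. In these paths a spectator $z_j\in U_1$ enters only through lower terms of $W$ and through $X_j/(X-X_j)$. By induction, $D_jW^{(m)}\to0$ whenever $X(\lambda)$ tends to $0$ or $\infty$. This settles the case $I\ne\emptyset$.

For $I=\emptyset$, recall [St] that $\mathcal D=e^{\mathcal H}$, where

$$\mathcal H=\tfrac12\sum_{k,l}\big(\hbar^2kl\,p_{k+l}\partial_{p_k}\partial_{p_l}+(k+l)p_kp_l\partial_{p_{k+l}}\big)+\tfrac{\hbar\mathfrak b}2\sum_kk(k-1)p_k\partial_{p_k}.$$

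Counting weights shows that the coefficient of $X^k$ in $H_{g,1}$ involves $2g-1+k$ factors of $\mathcal H$. For $g\ge1$, the resulting cut-and-join equation is

$$2(2g-1+z\partial_z)H_{g,1}=D_1D_2H_{g-1,2}(z,z)+\sum_{\substack{g_1+g_2=g\\g_1,g_2>0}}DH_{g_1,1}\,DH_{g_2,1}+\mathfrak b(D-1)DH_{g-\frac12,1}.$$

The right side is bounded at infinity, by the estimate above with $U_1$ empty. Integrating along rays shows that $H_{g,1}$ is bounded. So $\omega^H_{g,1}$ is regular at infinity, which proves part 3. ∎

## 8. Special cases

**The unrefined recursion.** Let $\mathfrak b=0$ and $\omega_{1/2,1}=0$. By induction, $R$ is symmetric in $z,z'$. So $\eta=0$ and $\bar\omega(z,z';I)=\omega(z',I)$. Nodes contribute nothing, and (3) is the recursion of [EO].

**Degree two.** Consider a refined spectral curve $y^2=q(x)$ over $\mathbb P^1$, without nodes, with $\omega_{1/2,1}(z)+\omega_{1/2,1}(z')=-\mathfrak b\,dy/y$ as in [Os]. Then $\eta$ is regular over $\mathcal P$:

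- where $\Delta$ has no pole, this was shown in Step 1;
- where $\Delta$ has a multiple pole, it follows from tameness of $R$;
- at a simple pole, which is unramified, induction shows that the numerator of (2) has at most a simple pole.

In weight at least 2, $\omega+\bar\omega$ therefore comes from a holomorphic form on $\mathbb P^1$, and vanishes. Hence $\bar J=(x-x_1)^{-2}-J$, and the condition on $\sigma_2$ in (6) is the loop equation of the $\beta$-ensemble. For these curves, Theorem A gives the symmetric, normalized solution in every genus that Osuga conjectured. His conjecture also includes singular curves and Bessel-type points, for which we make no claim.

**A check in degree three.** Take $G=1+u^3$ and $y=z$. The Jack functions of degree two are proportional to $p_1^2+\hbar\sqrt\alpha\,p_2$ and $p_1^2-\hbar p_2/\sqrt\alpha$. They give $H_{1/2,2}=\mathfrak bX_1X_2+\cdots$.

In the recursion, $\eta_{1/2,2}=\mathfrak b\,d\big((B(z',z_1)-B(z,z_1))/\Delta\big)$. As $z_0,z_1\to0$, each of the two points $a\sim z_1$ contributes $\frac{\mathfrak b}2dz_0dz_1$ to (3), and the three ramification points contribute zero. The two computations agree, and the whole value comes from the antidiagonal terms.
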